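\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\begin{center}
{\LARGE\bf Families of Lagrangian fibrations on non-K\"ahler holomorphically symplectic manifolds}
\end{center}
\begin{center}
Claude\\
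Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Kamenova and Verbitsky showed that a compact manifold with $b_2\ge7$ carries finitely many deformation types of Lagrangian fibrations with K\"ahler total space. We extend this finiteness to fibrations $X\to\PP^n$ with polarized fibers, on simply connected compact holomorphically symplectic manifolds, which have no deformation bimeromorphic to a K\"ahler one. For $n\ge65$ and $b_2\ne5$ we classify them: they are the deformations of twisted generalized Kummer varieties. They form infinitely many deformation types in each such dimension. On a given manifold, the number of types is at most the number of divisors of $n+1$.
\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

Kamenova and Verbitsky \cite{KV} proved that the Lagrangian fibrations on hyperk\"ahler manifolds diffeomorphic to a given manifold with $b_2\ge7$ fall into finitely many deformation types. For K\"ahler total spaces much more is now known. Finiteness holds in each dimension \cite{EFGMS}, and the SYZ conjecture is a theorem \cite{EM}. Fu, Wang and Zheng \cite{FWZ} identified the manifolds with $b_2\ge23$ in dimension at least $20$. A classification of all hyperk\"ahler manifolds with $b_2\ge5$ has been announced in \cite{JS}.

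All these results assume a K\"ahler metric. This is a real restriction: Guan \cite{Gu} and Bogomolov \cite{Bo} constructed simply connected compact holomorphically symplectic manifolds which are not K\"ahler. Non-K\"ahler examples also arise by regluing a Lagrangian fibration along fiberwise translations; such Shafarevich--Tate twists are studied in \cite{AR,Ab}. Neither the global Torelli theorem nor a projective model is available for them. Finiteness in a fixed dimension is in fact false (Proposition \ref{kummer}).

We prove that finiteness on a fixed manifold survives in large dimension, with an explicit bound. We obtain it from a classification. Let $X\to\PP^n$ be a Lagrangian fibration in the sense of Definition \ref{def}, with $n\ge65$ and $b_2(X)\ne5$. Then either it deforms to a fibration on a Moishezon manifold, or it deforms to one of the twisted Kummer fibrations $X(k,d)$, where $k\ge1$ and $d$ divides $n+1$ (Theorem \ref{main}). The product $kd$ is the order of the torsion of $H^3(X,\Z)$. The cases left open are listed in Remark \ref{open}.

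The proof recovers an abelian surface from the variation of Hodge structure of the fibration. Section \ref{lines} adapts the method of \cite{FWZ}: parabolic cohomology on lines, evaluation maps, and cup products in degree three. There it is used for projective $X$ with $b_2\ge23$, where a root system is available. We use a theorem of Guralnick and Saxl in its place. The use of the Radon transform to find a surface also appears in \cite{JS}. The classification announced there is not used in this paper.

\subsection{Lagrangian fibrations}

\begin{definition}\label{def}
Let $X$ be a simply connected compact complex manifold of dimension $2n$ with a closed non-degenerate holomorphic $2$-form $\sigma$. A {\bf Lagrangian fibration} is a surjective holomorphic map $f:X\to B=\PP^n$ with connected fibers, such that $\sigma$ vanishes on the general fiber. We require it to admit a {\bf polarization}: a section $\theta\in H^0(B,R^2f_*\Z)$ which, locally on $B$, is the class of a relatively ample line bundle. A {\bf deformation} is a holomorphic family of such maps over a connected base.
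\end{definition}

\begin{remark}
On a simple hyperk\"ahler manifold, the base of a Lagrangian fibration is always $\PP^n$ \cite{OAI,Liu}, and a polarization always exists \cite{Ca}. So the definition includes all the fibrations of \cite{KV}.
\end{remark}

\begin{definition}
A Lagrangian fibration is {\bf strongly non-K\"ahler} if no deformation of it has total space bimeromorphic to a K\"ahler manifold.
\end{definition}

Put $\ell=c_1(f^*\cO(1))$. Let $j:B^\circ\to B$ be the complement of the discriminant $\Delta$. On $B^\circ$ we have the local systems $V=R^1f_*\Q$ and $\Lambda=H_1(X_b,\Z)$. A Zariski open set $U\subset B$ is called {\bf big} if its complement has codimension at least two. We always take $U$ so small that $\Delta\cap U$ consists of general points of $\Delta$.

\subsection{Local structure}

The following facts are local on the base. They hold for a projective morphism from a holomorphically symplectic manifold onto a ball, with connected Lagrangian fibers, and hence for $f$.

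\begin{theorem}\label{local}
\begin{enumerate}
\item[(a)] (\cite{Ma,Sc}) The map $f$ is flat. Contraction with $\sigma$ and $\theta$ gives isomorphisms $R^if_*\cO_X\cong\Omega^i_B$.
\item[(b)] (\cite{Sa}) These sheaves are the canonical extensions of the corresponding Hodge bundles, and $R^1f_*\Q=j_*V$. If a positive power of a line bundle $M$ comes from $B$, then $Rf_*M$ is locally the sum of its cohomology sheaves, and these are torsion-free. By duality they are locally free.
\item[(c)] (\cite{Ma,HO}; see \cite[Lemma 2.2]{FWZ}) Suppose the fiber over a general point of a divisor is reduced, and let $\tau$ be the local monodromy. Then $\tau=1$ and the fiber is smooth; or $\tau$ is a transvection; or $\rk(\tau-1)=2$ and $\tau$ has eigenvalues $\zeta^{\pm1}$ of order $3$, $4$ or $6$. If $\tau$ is a transvection and $(\tau-1)\Lambda$ is saturated, then near that point the smooth locus of $f$ is a torsor under $\Omega^1_B/j_*\Lambda$.
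\item[(d)] ($\delta$-regularity, \cite[Section 6]{dCKS}) At a general point of a subvariety of codimension $k$, the local monodromy group fixes a subspace of $V$ of codimension at most $2k$. \qed
\end{enumerate}
\end{theorem}

\subsection{The Radon transform and linear groups}

\begin{theorem}[\cite{Br}]\label{radon}
The Radon transform gives a bijection between non-constant simple perverse sheaves on a projective space and on its dual, once constant constituents are discarded. It preserves the multiplicities in the characteristic cycle away from the zero section, the conormal variety of a subvariety corresponding to that of its dual. \qed
\end{theorem}

\begin{theorem}[{\cite[Theorem 7.1]{GS}}]\label{gs}
Let $r>10$, and let $\mathsf G\subset GL_r(\C)$ be a Zariski closed, irreducible, primitive and tensor-indecomposable subgroup. Suppose that some non-scalar element has an eigenspace of codimension at most $\max(2,\sqrt r/2)$. Then either $\mathsf G$ contains $SL_r$, $\Sp_r$ or $SO_r$, or, modulo scalars, it is $A_{r+1}$ or $S_{r+1}$ in the standard representation. \qed
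\end{theorem}

\section{Non-K\"ahler symplectic geometry: preliminary results}

\subsection{Deformations and the Bogomolov--Beauville--Fujiki form}

\begin{lemma}\label{coh}
Let $f:X\to B$ be a Lagrangian fibration, $n\ge2$.
\begin{enumerate}
\item[(a)] The algebra $H^*(X,\cO_X)$ is generated by $\bar\sigma$, and $H^1(X,f^*\cO(1))=0$.
\item[(b)] If $c_1(M)\in\Q\ell$, then $\chi(X,M)=n+1$.
\item[(c)] The monodromy invariants in $\bigwedge^2V$ are the multiples of $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Theorem \ref{local}(a), Bott's formula and $\int(\sigma\bar\sigma)^n\ne0$. The same theorem gives $\chi(f^*\cO(m))=c_n(T_B)=n+1$ for all $m$. So (b) follows from the Riemann--Roch formula.

The $(0,2)$-part of an invariant class in $\bigwedge^2V$ is a section of $\Omega^2_B$, so it vanishes. Comparing the class with $\theta$, we obtain an endomorphism of $V$ of type $(0,0)$. It acts on the simple bundle $R^1f_*\cO_X=\Omega^1_B$ by a scalar. This proves (c).
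\end{proof}

The next statement is essentially in \cite{KaV,KuV}.

\begin{proposition}\label{torelli}
The Kuranishi space of $(X,\sigma)$ is smooth. The classes $[\sigma_t]$ fill a germ of a hypersurface in $H^2(X,\C)$, with tangent spaces
$F^1_t=\ker\big(H^2(X,\C)\to H^2(X_t,\cO)\big)$.
There is a quadratic form $q$ with $\int x^{2n}=q(x)^n$, and $x\in F^1_t$ if and only if $q(x,\sigma_t)=0$.
\end{proposition}

\begin{proof}
The deformations of $(X,\sigma)$ are controlled by $\mathbb H^*(\Omega_X^{\ge1})$. By Lemma \ref{coh}, the maps $H^i(X,\C)\to H^i(X,\cO)$ are all surjective. By induction on the length, the same holds over any Artin base. Hence the groups $\mathbb H^*(\Omega^{\ge1})$ are free and commute with base change. The $T^1$-lifting criterion gives smoothness. The differential of the period map is the inclusion $\mathbb H^2(\Omega^{\ge1})=F^1\subset H^2(X,\C)$.

Let $p=0$ be the Zariski closure of our germ. Since $\sigma_t^{n+1}=0$, the non-zero real polynomial $\int x^{2n}$ is divisible by $p^n$. If $\deg p=2$, take for $q$ a multiple of $p$. If $\deg p=1$, then $p$ is not proportional to $\bar p$, because $\bar\sigma\notin F^1$; take a multiple of $p\bar p$.
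\end{proof}

\begin{proposition}\label{snk}
The fibration $f$ is strongly non-K\"ahler if and only if $H^2(X,\Q)$ restricts to zero on a smooth fiber. If it is, then $f$ extends to every small deformation of $(X,\sigma)$. If it is not, then $f$ deforms to a fibration on a Moishezon manifold.
\end{proposition}

\begin{proof}
Vanishing of the restriction is invariant under deformations. It fails on a manifold bimeromorphic to a K\"ahler one, since a K\"ahler current restricts non-trivially to a general fiber.

Suppose the restriction is non-zero. By Lemma \ref{coh}(c), some $x\in H^2(X,\Z)$ restricts to a positive multiple of $\theta$, and so $q(x,\ell)\ne0$. Reglue $X$ by the time $t$ flows of a cocycle of closed $1$-forms representing $c_1(\cO(1))$. This deformation of $f$ has periods $[\sigma]+t\ell$, after rescaling $t$; see \cite{AR}. For one value of $t$, the class $x$ is that of a line bundle, ample on the general fiber. That member is Moishezon.

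Suppose the restriction is zero. Then $\int\ell^nx^n=0$ for all $x$, so $\ell\in\ker q$. Therefore $f^*\cO(1)$ extends to the Kuranishi family. Its sections extend by Lemma \ref{coh}(a), and we get a flat family $f_t$. The smooth fibers are tori on which $[\sigma_t]$ vanishes, so they are Lagrangian. By semicontinuity the sheaves $R^2f_{t*}\cO$ form a locally free deformation of $\Omega^2_B$, and have no sections. The section $\theta$ extends to nearby $t$ and maps to zero in these sheaves. It is thus locally the class of a line bundle on the family, and relative ampleness is open.
\end{proof}

\subsection{Very general fibrations}

Put $T=IH^1(B,V)$. For a general line $L\subset B$, it is a Hodge substructure of the polarized weight two structure $H^1(L,j_*V)$ of \cite{Zu}. The latter has
\begin{equation}\label{h20}
h^{0,2}=h^1(L,\Omega^1_B|_L)=1 .
\end{equation}
Its $(2,0)$-part is spanned by $[\sigma]$ and lies in $T_\C$.

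\begin{proposition}\label{general}
Let $f$ be a very general small deformation of a strongly non-K\"ahler fibration, $n\ge6$. Then:
\begin{enumerate}
\item[(a)] The pullback of every prime divisor of $B$ is a prime divisor.
\item[(b)] $\dim T=b_2-1$, $T$ has no non-zero Hodge classes, and $d_2\theta\in H^2(B,j_*V)$ has non-zero image in $IH^2(B,V)$.
\item[(c)] $\Lambda$ is generated by the sublattices $\Lambda\cap(\tau-1)\Lambda_\Q$, where $\tau$ runs over the meridians of $\Delta$.
\item[(d)] The monodromy of $V$ is Zariski dense in $\Sp(V)$.
\end{enumerate}
\end{proposition}

For K\"ahler $X$, the absence of multiple fibers and the primitivity of $\ell$ are proved in \cite{KOS}, also by a computation with sheaves on $\PP^n$.

\begin{proof}
{\it Irreducibility.} Suppose $f^*D=mE+E'$, with $E$ prime and not contained in $E'\ne0$. As $X$ is very general, $q(E,\sigma_t)=0$ for all $t$. Hence $E$ is orthogonal to $F^1$, which contains $E'$. It follows that $\int_{E\cdot E'}(\sigma\bar\sigma)^{n-1}=0$. But some component of $E\cap E'$ dominates $D$. It is preserved by the Hamiltonian flows of $n-1$ functions restricting to coordinates on $D$, so it is generically symplectic. The integral is therefore positive, a contradiction.

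{\it Multiplicity.} Suppose $f^*D=mE$ with $m$ prime, and put $\delta=\deg D$. Since $\Pic X$ is torsion-free, $m\nmid\delta$. Put $\cF^i=R^if_*\cO(E)$. Near a general point of $D=\{t=0\}$, the base change $t=u^m$ gives an \'etale cover of $X$ which is again a Lagrangian fibration. Apply Theorem \ref{local}(a) to it and take invariants in $u^{-1}\Omega^i$. We get $\cF^i=\Omega^i_B(\log D)$ in codimension one. As these sheaves are locally free, $\cF^i=\bigwedge^i\cF^1$.

We have $H^p(\cF^i(a))=0$ for $p>0$ and $a+\delta/m>0$. To see this, pull $f$ back by the $m$-th power map of $\PP^n$ in general coordinates. Then $\cO(E)$ becomes $\cO(\delta)$ up to torsion. Saito's vanishing theorem \cite{Sa} applies to the direct images, which are polarized by $\theta$, and we descend by the trace. Dually, $H^p(\cF^i(a))=0$ for $p<n$ and $a+\delta/m<0$. Horrocks' criterion now gives $\cF^1=\bigoplus\cO(-a_i)$.

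The inclusion $\Omega^1_B\subset\cF^1$ gives $a_i\le1$, and Lemma \ref{coh}(b) gives $\prod a_i=n+1$. So some number $k>0$ of the $a_i$ are negative, with sum $-s\le-k-1$, and the others equal $1$. Comparing degrees, $\delta=k+1+s\le2s$. Hence $-s+\delta/m<0$, although $\cF^k(-s)$ has a section. This proves (a).

(b) Let $U$ be big and $X_U=f^{-1}(U)$. Then $H^2(X_U)=H^2(X)$. Taking residues along $B\setminus U$ shows that $H^3(U,\Q)$ injects into $H^3(X_U,\Q)$. By (a) and the Leray spectral sequence, $H^2(X,\Q)/\Q\ell=H^1(U,j_*V)=T$. Since $\theta$ does not lift to $H^2(X_U,\Q)$, the image of $d_2\theta$ in $H^2(U,j_*V)=IH^2(U,V)$ is non-zero.

A Hodge class in $T$ remains a Hodge class for nearby $t$, because $X$ is very general. For the intersection form of $H^1(L,j_*V)$, it is then orthogonal to all $\sigma_t$. So it is orthogonal to $F^1$ and to $\bar\sigma$, hence to $T$, and it vanishes.

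(c) First, $\ell$ is primitive. Indeed, let $M$ be a root of $f^*\cO(1)$. If $M$ is non-trivial on the general fiber, then $Rf_*M=0$ by Theorem \ref{local}(b), contrary to Lemma \ref{coh}(b). So $M$ is given by a vertical divisor, and it is a pullback by (a).

A character $\Lambda\to\Q/\Z$ killing the given sublattices is a section of $R^1f_*(\Q/\Z)$ over a big $U$. By primitivity, $H^2(U,\Q/\Z)$ injects into $H^2(X_U,\Q/\Z)$. So the character comes from $H^1(X_U,\Q/\Z)=0$.

(d) Compare \cite[Proposition 2.4]{FWZ}. Suppose that the monodromy is finite, or that $V_\C$ is reducible. Flat endomorphisms of type $(0,0)$ act on $\Omega^1_B$ by scalars, so in both cases $V^{1,0}$ is flat and irreducible. The monodromy is then a finite irreducible group of rank $n\ge5$, generated by complex reflections of order at least $3$. There is no such group in the Shephard--Todd list.

So the monodromy is infinite and irreducible. It cannot permute lines spanning $V_\C$, since the identity component of its Zariski closure is semisimple. By Theorem \ref{local}(c), a meridian cannot move a block of dimension at least two: this would force $\rk(\tau-1)>2$ or an eigenvalue $-1$. Nor can it preserve a tensor decomposition: this would force $\rk(\tau-1)>2$, or rank two with a single eigenvalue on the image. Now apply Theorem \ref{gs}.
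\end{proof}

\subsection{Twisted Kummer fibrations}\label{tk}

Let $n\ge4$, and let $(S,H)$ be an abelian surface with a polarization of type $(1,n+1)$, such that all curves in $B=|H|$ are integral. Let $\pi:\cC\to B$ be the universal curve; $\cC$ is a projective bundle over $S$. Put $J=\Pic^0(\cC/B)$. The sum map gives an exact sequence of analytic sheaves
\[0\to P\to J\to S\to0 .\]
A fiber $K$ of the sum map on a compactified relative Jacobian is a hyperk\"ahler manifold of generalized Kummer type, with a Lagrangian fibration over $B$ \cite{De,Yo}. The group $P$ acts on it. So each $\xi\in H^1(B,P)$ defines a reglued compact manifold $K^\xi\to B$; compare \cite{AR,Ab}.

Let $h$ be the hyperplane class of $B$. Some class in $H^2(S,\Z)$ has degree one on the curves, so
\begin{equation}\label{split}
R\pi_*\Z=\Z\oplus R^1\pi_*\Z[-1]\oplus\Z[-2].
\end{equation}
Therefore $H^2(B,R^1\pi_*\Z)=H^3(\cC,\Z)=H^3(S,\Z)\oplus hH^1(S,\Z)$. As $R^1\pi_*\cO=\Omega^1_B\oplus\cO^2$, the exponential sequence presents $H^1(B,J)$ as an extension of this group by a quotient of $\C$. The map to $H^1(B,S)=H^3(S,\Z)$ sends $\alpha_3+h\alpha_1$ to $\alpha_3+H\alpha_1$, and $J(B)\supset\Pic^0(S)$ maps onto $S$. We obtain an exact sequence
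\begin{equation}\label{sha}
\C\to H^1(B,P)\xrightarrow{\ \alpha\ }H^1(S,\Z)\to0 .
\end{equation}
If $\alpha(\xi)\ne0$, write $\alpha(\xi)=k\alpha_0$ with $k\ge1$ and $\alpha_0$ primitive. Let $d$ be the divisibility of $H\alpha_0$ in $H^3(S,\Z)$. It divides $n+1$, and every divisor occurs.

\begin{proposition}\label{kummer}
If $\alpha(\xi)\ne0$, then $K^\xi\to B$ is a strongly non-K\"ahler Lagrangian fibration with $b_2=6$. Its deformation type depends only on $n$, $k$ and $d$; we denote it by $X(k,d)$. The torsion of $H^3(K^\xi,\Z)$ is cyclic of order $kd$.
\end{proposition}

\begin{proof}
Translation by a local section of $P$ adds to $\sigma$ the pullback of a closed holomorphic $2$-form. Since $H^1(B,\Omega^2_{\rm cl})=0$, the local symplectic forms can be corrected so that they glue. Sections of $J$ are locally exponentials, so they preserve the local classes of an ample bundle on the compactified Jacobian. Hence $K^\xi$ is polarized.

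{\it The deformation type.} By \eqref{sha}, it depends only on $(S,H,\alpha)$. The computation above works equally over $B$ times a small ball of periods. The admissible periods form the complement of a proper analytic subset of the Siegel space, which is connected. So the type depends only on the orbit of $\alpha$ under the automorphisms of the symplectic lattice $H^1(S,\Z)$.

Choose a symplectic basis with $\langle e_1,e_1'\rangle=1$ and $\langle e_2,e_2'\rangle=n+1$. The group $SL_2(\Z)^2$ brings $\alpha_0$ to $ae_1+be_2$ with $a,b$ coprime. The automorphism $e_1\mapsto e_1+e_2'$, $e_2\mapsto e_2+(n+1)e_1'$ makes the component in the second plane primitive. Then $SL_2(\Z)^2$ brings the vector to $de_1+e_2$.

{\it Topology.} We may assume that $H$ generates $NS(S)$; it is then very ample. The lattice $\Lambda=\ker(H_1(C_b)\to H_1(S))$ is generated by the vanishing cycles, and $K^\xi\to B$ has local sections. So $K^\xi$ is simply connected.

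Let $\theta_0$ be the intersection form on $\Lambda$, which is primitive. Invariance of an alternating $\Q/\Z$-valued form $\beta$ under the transvection in a vanishing cycle $\delta$ gives $\beta(\cdot,\delta)=a\theta_0(\cdot,\delta)$ for some $a\in\Q/\Z$. The vanishing cycles are conjugate, so over a big $U$ we have $H^0(U,R^2f_*\Q/\Z)=(\Q/\Z)\theta_0$.

The groups $H^3(U,\Z)$ and $H^3(\cC_U,\Z)/H^3(\cC,\Z)$ are torsion-free, by residues. We have $R^1f_*\Z=R^1\pi_*\Z/H^1(S,\Z)$ on $U$. By \eqref{split}, the group $H^2(U,R^1f_*\Z)$ is therefore torsion-free and contains $H^3(S,\Z)$ as a saturated subgroup. In particular $H^1(U,R^1f_*\Q/\Z)$ is divisible. The class $d_2\theta_0$ vanishes for the projective manifold $K$. Regluing adds the contraction of $\theta_0$ with the class of $\xi$, so for $K^\xi$ we have $d_2\theta_0=\pm H\alpha$. This class is non-zero, of divisibility $kd$. Thus $K^\xi$ is strongly non-K\"ahler, and $b_2=1+\dim H^2(S)_{\rm prim}=6$.

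Finally, $H^3(U,\Q/\Z)$ injects into $H^3(K^\xi_U,\Q/\Z)$, because of the local sections. By the Leray spectral sequence, $H^2(K^\xi,\Q/\Z)$ is an extension of $\ker d_2\cong\Z/kd$ by a divisible group. This gives the torsion of $H^3$.
\end{proof}

\section{Main results}

\subsection{Classification and finiteness}

\begin{theorem}\label{main}
Let $f:X\to\PP^n$ be a strongly non-K\"ahler Lagrangian fibration, with $n\ge65$ and $b_2(X)\ne5$. Then a very general small deformation of $f$ is isomorphic to a twisted Kummer fibration $K^\xi$. In particular, $f$ has deformation type $X(k,d)$ for some $k\ge1$ and some $d$ dividing $n+1$.
\end{theorem}

\begin{corollary}\label{finite}
Let $M$ be a compact simply connected manifold of real dimension $4n\ge260$ with $b_2(M)\ne5$. The number of deformation types of strongly non-K\"ahler Lagrangian fibrations with total space homotopy equivalent to $M$ is at most the number of divisors of $n+1$. It is zero unless $b_2(M)=6$. In particular, if $b_2(M)\ge7$, then every Lagrangian fibration on $M$ deforms to one on a Moishezon manifold.
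\end{corollary}

\begin{proof}
By Proposition \ref{kummer}, $M$ determines $kd$, so the type is determined by $d$. The last assertion follows from Proposition \ref{snk}.
\end{proof}

The rest of the paper proves Theorem \ref{main}. From now on $n\ge65$, and $f$ is very general as in Proposition \ref{general}.

\subsection{Lines in the base}\label{lines}

Let $G$ be the Grassmannian of lines in $B$, and let $G_b=\PP(T_bB)$ be the set of lines through $b$. Let $W$ be the orthogonal complement of the monodromy invariants in $H^1(L,j_*V)$. By \eqref{h20} it has type $(1,1)$, so its monodromy group $\Gamma$ is finite. Let $\hat G\to G$ be the corresponding normal Galois cover. For general $b$, its restriction $D_b\to G_b$ is normal and irreducible \cite[Lemma 3.1]{FWZ}.

Let $A\to B^\circ$ be the polarized abelian scheme with homology $\Lambda$. The elements $\gamma$ of a suitable lattice in $W$ are classes of sections of $A$ over $L$ \cite{Zu}. They define rational maps $\nu_\gamma$ from the universal line over $\hat G$ to $A$, additive in $\gamma$. These restrict to maps $\nu_\gamma:D_b\dashrightarrow A_b$. We write $u_\gamma=\nu_\gamma^*u$, and extend this linearly to $\gamma\in W_\C$ and $u\in V_{b,\C}$.

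The class $[\sigma]\in T^{2,0}$ is represented by an additive $2$-form on $A$, holomorphic on any smooth compactification. It identifies $T_bB$ with $V_b^{1,0}$. Its pullback by $\nu_\gamma$ is a holomorphic form on a $\PP^1$-bundle. Hence it comes from a closed $2$-form $\sigma_\gamma$ on $\hat G$, which vanishes on each $D_b$. In the chart of lines $(s:t:sx+ty)$, with $x,y\in\C^{n-1}$, this means that
\begin{equation}\label{Q}
\sigma_\gamma=\sum Q_{ij}\,dx_i\wedge dy_j,\qquad Q_{ij}=Q_{ji}.
\end{equation}
On $D_b=\{x={\rm const}\}$, the holomorphic forms $u_\gamma$ span the same space as the forms $\sum_jQ_{ij}dy_j$. The form $u_\gamma$ vanishes at all points over $[u]\in G_b$. We call the generic rank of $Q$ the {\bf rank} of $\gamma$.

Fix a very general $b$. By Proposition \ref{general}(d), the Hodge group of $V_b$ is $\Sp(V_b)$. Let $h$ be the hyperplane class of $G_b$. Let $\cR^\bullet$ be the subring generated by $h$ and the $u_\gamma$ in the complex cohomology of a resolution of $D_b$. It is a representation of $\Sp(V_b)\times\Gamma$. The next lemma follows \cite[Section 3]{FWZ}.

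\begin{lemma}\label{cubic}
\begin{enumerate}
\item[(a)] For $\gamma\ne0$, the map $u\mapsto u_\gamma$ is injective. The ranks of $\gamma$ and $\bar\gamma$ are equal.
\item[(b)] $W_\C$ is irreducible or zero. Every $\Gamma$-equivariant map $W_\C\to\cR^3$ has the form $\gamma\mapsto hu_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By equivariance, the map is injective or zero. The $\gamma$ for which it is zero form a rational subspace. For a rational $\gamma$ in this subspace, $\nu_\gamma$ is constant on the $D_b$. It comes from a section over $B$, so $\gamma$ is invariant, and $\gamma=0$. Next, $\gamma$ has rank at least $k$ exactly when $\nu_\gamma^*$ is non-zero on the primitive part of $\bigwedge^kV_{b,\C}$. This condition is stable under conjugation.

(b) A curve in the graph of $\nu_\gamma$ lying over $[u]$ is annihilated by $u$. As $A_b$ is simple, it maps to a point. So the $\nu_\gamma$ are morphisms on $D_b$. Hence $\cR^k$ is a subquotient of $IH^k(D_b)$, and the multiplicity space of a constituent $W'$ of $W_\C$ in $\cR^k$ is a subquotient of $IH^k(G_b,W'^*)$.

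Apply the decomposition theorem to the projection ${\rm Bl}_bB\to G_b$. For $k=1,3$, it shows that $IH^k(G_b,W)$ is, up to Tate twists, a summand of
\[IH^{k+1}({\rm Bl}_bB,V)=IH^{k+1}(B,V)\oplus V_b .\]
The first summand does not depend on $b$, whereas $\cR^k$ has no $\Sp(V_b)$-invariants for odd $k$. So the multiplicity spaces add up to at most one copy of $V_b$. For $k=1$, together with (a), this gives irreducibility. For $k=3$ it gives the second assertion, since multiplication by the nef and big class $h$ is injective on $\cR^1$.
\end{proof}

\begin{lemma}\label{small}
We have $W\ne0$, and one of the following holds.
\begin{enumerate}
\item[(i)] Some $g\in\Gamma$ has $1\le\rk(g-1)\le2$, and its eigenvalues other than $1$ are simple.
\item[(ii)] The subgroup $N\subset\Gamma$ generated by the elements with $\rk(g-1)\le4$ has abelian quotient.
\end{enumerate}
\end{lemma}

\begin{proof}
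Suppose $\Delta$ has a component of degree at least two, with meridian $\tau$. Let $L$ turn around a general tangent line to it. The vanishing cycles form the space ${\rm im}(\tau-1)$, with monodromy $-\tau$. This has no eigenvalue $1$, so the space is a summand of $H^1(L,j_*V)$, with trivial action on a complement. Theorem \ref{local}(c) gives (i).

Now suppose $\Delta$ is a union of hyperplanes. Restrict to a general plane $\Pi$. The Radon transform of $IC(V|_\Pi)$ is supported on a linear subspace of $\Pi^\vee$. If this subspace were proper, all lines of $\Delta\cap\Pi$ would be concurrent, contrary to Theorem \ref{local}(d) and Proposition \ref{general}(d). So the transform is $IC(W)$, and $W\ne0$. It is branched along an arrangement of lines. Its monodromy group is all of $\Gamma$, because $D_b$ is irreducible.

Let $p\in\Pi^\vee$, and let $g_i$ be meridians of the lines through $p$. By Theorem \ref{radon}, the multiplicity of $T_p^*\Pi^\vee$ in the characteristic cycle of $IC(W)$ is at most two. Let $W'$ be an irreducible summand of dimension at least two for the local group at $p$, and put $r_i=\rk(g_i-1|W')$. The product of the $g_i$ acts on $W'$ by a scalar.

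If this scalar is $1$, then $W'$ contributes $\dim W'$ to the multiplicity. Otherwise it contributes $\sum r_i-\dim W'$. In both cases the contribution is at least each $r_i$, since the other meridians have no common fixed vector. So each $g_i-1$ has rank at most two on the sum of all such $W'$. The commutators of the $g_i$ therefore lie in $N$.

All local groups thus have abelian image in $\Gamma/N$. The local groups along one line generate $\Gamma$, because a neighborhood of this line contains a general line. So each meridian is central in $\Gamma/N$, which gives (ii).
\end{proof}

\begin{proposition}\label{rankone}
Some $\gamma\in W_\C$ has rank one.
\end{proposition}

\begin{proof}
Suppose not. For a subspace $E\subset W_\C$ with an orthonormal basis $(e)$, put
\[\omega_E(u,v)=\sum_eu_ev_{\bar e},\qquad
\eta_E=\sqrt{-1}\sum_{u,e}\big(u_e\overline{u_e}+u_{\bar e}\overline{u_{\bar e}}\big).\]
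In the second sum, $u$ runs over an orthonormal basis of $V_b^{1,0}$. The class $\eta_E$ is the $\Sp(V_b)$-invariant contraction of $\omega_E$. It is represented by a semipositive form. The rank of this form is the dimension of the span of the holomorphic forms $u_\gamma$, $\gamma\in E+\bar E$. Write $W_\C={\rm Ind}_{\Gamma_0}^\Gamma W_0$ with $W_0$ primitive.

{\it Step 1. For any non-zero holomorphic $u$, the forms $u_\gamma$, $\gamma\in W_0$, span the cotangent space of $D_b$ at a general point.} Put $\omega=\omega_{W_0}$ and $\eta=\eta_{W_0}$. By Frobenius reciprocity, Lemma \ref{cubic}(b) and Schur's lemma,
\[\eta\,w_\gamma=\lambda h\,w_\gamma\qquad(w\in V_{b,\C},\ \gamma\in W_0)\]
for a constant $\lambda$. Take $w$ holomorphic and pair with $h^{n-3}\overline{w_\gamma}$. This shows that $\lambda\ge0$, and that $\lambda=0$ would force $\gamma$ to have rank one. So $\lambda>0$. Then $\eta^{n-1}=\lambda^{n-2}h^{n-2}\eta\ne0$, and $\eta$ has rank $n-1$.

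For holomorphic $u,v,w$ and $\gamma$ in $W_0$ or $\bar W_0$, the class $\omega(u,v)w_\gamma$ has type $(3,0)$. By Lemma \ref{cubic}(b) it vanishes. These $w_\gamma$ span at least three dimensions, so $\omega(u,v)=0$. By equivariance, $\omega$ is then a multiple of $\theta\otimes\eta$. Hence $\eta$ is cohomologous to a multiple of $\sum_eu_e\overline{u_e}$, and the claim follows from $\eta^{n-1}\ne0$.

{\it Step 2. $W_0$ is a twist of the standard representation of a symmetric group.} By Step 1, $\dim W_0\ge64$. In both cases of Lemma \ref{small}, there are therefore elements $g\ne1$ with $\rk(g-1)\le4$. They preserve every block, and one of them acts non-trivially on $W_0$.

Write $W_0=W_1\otimes W_2$ as a projective representation, with $W_2$ tensor-indecomposable and $g$ non-scalar on it. Then $W_2$ is primitive, $\dim W_1\le4$, and $g$ has an eigenspace of codimension at most $4/\dim W_1$ in $W_2$. By Theorem \ref{gs}, $W_2$ is the standard representation of $S_k$, with $k\ge17$, and $\Gamma_0$ acts through $GL(W_1)\times S_k$.

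An element with $\rk(g-1)\le4$ acts trivially on $W_1$. In case (i), the simple eigenvalue then forces $\dim W_1=1$. In case (ii), $W_1$ is an irreducible representation of an abelian group, and again $\dim W_1=1$. So $W_0$ is spanned by vectors $\gamma_1,\dots,\gamma_k$ with sum zero, which $\Gamma_0$ permutes up to a character.

{\it Step 3.} Write $u_i$, $\omega_i$, $\eta_i$ for the classes attached to $\gamma_i$. The map $\gamma_i-\gamma_j\mapsto\omega_i(u,v)w_i-\omega_j(u,v)w_j$ is $\Gamma_0$-equivariant. By Lemma \ref{cubic}(b), for holomorphic $u,v,w$ the form $u_i\wedge v_{\bar\gamma_i}\wedge w_i$ is independent of $i$. So it is annihilated by each $u_j$. If $\gamma_i$ had rank at least four, we would get $u_i\wedge u_j=0$ for all $i,j$, contrary to Step 1. Hence $\eta_i+\eta_j$ has rank $r\le12$.

By the same lemma,
\[\eta_iw_i-\eta_jw_j=\mu h(w_i-w_j)\]
for a constant $\mu$. Take $w$ holomorphic and multiply by $(\eta_i+\eta_j)^{r-1}h^{n-2-r}\,\overline{(w_i-w_j)}$. The left side vanishes, since each term contains $r+1$ holomorphic forms from a space of rank $r$. The right side is a non-zero multiple of $\mu$. So $\mu=0$, and $\eta_iw_i$ is independent of $i$. As $\sum\overline{w_i}=0$, we obtain
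\[\sum_i\int\sqrt{-1}\,\eta_i\,w_i\overline{w_i}\,h^{n-3}=0 .\]
The terms are non-negative, so they all vanish. This says that $\gamma_i$ has rank one, a contradiction.
\end{proof}

\subsection{Reconstruction of the abelian surface}

\begin{proposition}\label{surface}
$IC(V)$ is the Radon transform of $IC(Z,\cL)$, where $Z\subset B^\vee$ is a non-degenerate surface which is not a cone, and $\cL$ is a local system of rank one and order at most two.
\end{proposition}

\begin{proof}
Take $\gamma$ of rank one. By \eqref{Q}, $\sigma_\gamma$ is proportional to $(p\cdot dx)\wedge(p\cdot dy)$, where $p$ defines a hyperplane containing the line. The kernel of a closed form is integrable. Evaluate $d(p\cdot dx)$ and $d(p\cdot dy)$ on pairs of vectors $(v,0)$, $(0,v')$ in the kernel. This shows that the hyperplane is constant along the leaves. The leaves have codimension two, and so do the lines in a hyperplane. Hence the map $\hat G\dashrightarrow B^\vee$ given by $p$ has a surface $Z$ as its image.

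The form $\sigma_\gamma$ descends to the Stein factorization $\hat Z$. The holomorphic forms $u_\gamma$ are pullbacks of the residues of $x\sigma_\gamma/b$ on the hyperplane section $\hat C_b\subset\hat Z$, where $x$ runs over the linear forms. By Lemma \ref{cubic}(a), $Z$ is non-degenerate. By irreducibility, $V_\C$ embeds into the local system $H^1(\hat C_b,\C)$. So $IC(V)$ is the transform of $IC(Z,\cL)$ for an irreducible $\cL$ with finite monodromy, of some rank $s$. Theorem \ref{radon} gives $\cL\cong\bar\cL$.

The universal hyperplane section is a projective bundle over $Z$. Computing its cohomology through its two projections gives
\begin{equation}\label{compare}
IH^2(Z,\cL)\cong T\oplus H^0(\cL),\qquad IH^3(Z,\cL)\cong IH^2(B,V).
\end{equation}

Suppose that the dual variety of $Z$ is not a hypersurface. Then $Z$ is a cone or a tangent developable. Let $F$ be a general ruling, and let $z_0\in F$ be the vertex or the point of tangency. Since $T^{2,0}\ne0$, we have $\dim IH^1(F,\cL)\ge2$; as $\cL$ is irreducible, it has no invariants on $F$. So the ranks of $g-1$, for the local monodromies $g$ on $F\setminus z_0$, add up to at least $s+2$.

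The hyperplanes containing a general ruling with multiplicity five form a family of codimension five. Let $b$ be a general one, with ruling $F$, and let $a$ be a general linear form. Near $F\setminus z_0$, the curve $b+\varepsilon a=0$ is a cyclic cover of degree five, branched at the zero of $a$. The monodromy around $\varepsilon=0$ acts on it as a deck transformation. For each of the four non-trivial characters $\chi$, it therefore has an eigenspace in $V$ of dimension at least $\dim IH^1(F,\cL\otimes\chi)$. This dimension is at least $(s+2)+s-2s=2$. It is at least $3$ unless $\cL\otimes\chi$ is unramified at $z_0$, which happens for at most one $\chi$. The total is at least $11$, contrary to Theorem \ref{local}(d).

So the dual variety is a hypersurface, and a general tangent section has one node. The monodromy $\tau$ around it is unipotent, and $\rk(\tau-1)=s$ by Theorem \ref{radon}. Theorem \ref{local}(c) gives $s=1$.
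\end{proof}

Let $S$ be the minimal resolution of the normal cover of $Z$ defined by $\cL$. Let $H$ be the pullback of $\cO(1)$, so that $H^2\ge n-1\ge64$. Let $\iota$ be the covering involution. A superscript minus denotes the anti-invariant part. If $\cL$ is trivial, then $\iota$ is the identity and the superscript is to be ignored.

\begin{proposition}\label{abelian}
$S$ is an abelian surface.
\end{proposition}

\begin{proof}
By \eqref{compare}, $H^0(K_S)^-$ is spanned by one form $\varpi$. The residue sequence gives $h^0(K_S+H)^-=1+\dim V^{1,0}=n+1$. Hence
\begin{equation}\label{sections}
H^0(K_S+H)^-=\varpi\cdot H^0(B^\vee,\cO(1)).
\end{equation}
We claim that $K_S\cdot H=0$. The degree of a curve will mean its intersection with $H$.

Suppose first that $S$ is covered by curves of degree at most two. They are not rational, so they are double covers of lines. Then $Z$ is the birational image of a geometrically ruled surface $p:Y\to C$ with fiber $F$. As $Z$ is not a cone, $H$ is ample on $Y$. Then $H-F$ is nef and big, since $(H-F)^2>0$ and a negative curve on $Y$ is a section.

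Let $\cF$ be the anti-invariant part of the direct image on $Y$ of the canonical sheaf of a smooth model of $S$. The Kawamata--Viehweg theorem gives $H^1(\cF(H-F))=0$ for every fiber $F$. Also $R^1p_*\cF=0$, so $\cF(H)$ is generated by sections on every fiber. Thus $\cF(H)$ is globally generated. By \eqref{sections}, $\varpi$ generates $\cF$, and the claim follows.

Otherwise $S$ has finitely many irreducible curves of degree at most two. Let $\Theta$ be a component of ${\rm div}\,\varpi$, and let $x\in\Theta$ be general. Put $\xi=\{x\}$ if $x$ is a base point of $K_S+H$; by \eqref{sections} this is so whenever $\iota x=x$. Otherwise put $\xi=\{x,\iota x\}$, a pair which $K_S+H$ does not separate. Reider's theorem \cite{Re} gives an effective divisor $E_\Theta\supset\xi$ with $H\cdot E_\Theta\le2$ and $-2\le E_\Theta^2\le0$. It contains $\Theta$, by finiteness.

Suppose that some $\Theta$ has positive degree, and put $E=E_\Theta$. A curve of degree one cannot contain two points with the same image. So Reider's list leaves only $E^2=0$ and $H\cdot E=\deg\xi$. In this case Reider's rank two bundle is an extension of $\cO(E)$ by $\cO(H-E)$, and its section gives $\cO_E(H-E)\cong\cO_E(\xi)$. A general hyperplane through the image of $x$ gives $\cO_E(H)\cong\cO_E(\xi)$. So $\cO_E(E)$ is trivial, and $E$ is nef.

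By the Hodge index theorem and $H^2\ge64$, we have $|E\cdot E_{\Theta'}|<1$ for every $\Theta'$. So $E$ is orthogonal to all components of ${\rm div}\,\varpi$. Hence $E$ comes from the minimal model, where it is a combination of fibers of an elliptic fibration. Since $\cO_E(E)$ is trivial, the coefficients are integers. The general fiber then has degree at most two, a contradiction. This proves the claim.

Now $K_S$ is effective, supported on the exceptional curves, and non-negative on each of them. So $K_S=0$. By \eqref{compare} and Proposition \ref{general}(b), $b_3(S)\ne0$. Hence $S$ is abelian.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

If $\cL$ is non-trivial, then $T=H^2(S,\Q)^-$ has dimension four and $b_2(X)=5$, which is excluded. So $\cL$ is trivial, $B=|H|$, and $T=H^2(S,\Q)_{\rm prim}$. By Proposition \ref{general}(b), $NS(S)=\Z H_0$. Let $\pi:\cC\to B$ be the universal curve, and let $h$ again be the hyperplane class of $B$. Then $V$ is the non-constant summand of $R^1\pi_*\Q$ over $B^\circ$.

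{\it The polarization is primitive.} The class $d_2\theta\in H^2(B,j_*V)$ defines a class $\alpha_3+h\alpha_1\in H^3(\cC,\Q)$ in the second step of the Leray filtration. Here $\alpha_3\in H^3(S,\Q)$ is non-zero, by Proposition \ref{general}(b).

Suppose $H\equiv mH_0$ with $m\ge2$. The pairs of curves $(C_1,C_2)$ with $C_1\equiv H_0$ and $C_1+C_2\in|H|$ form a variety $Y$, which maps to $B$. It is fibered in products of projective spaces over $\Pic^{H_0}(S)$. Integration along $C_1$ identifies $H^3(S,\Q)$ with $H^1(Y,\Q)$, and it kills the second step of the Leray filtration. So $\alpha_3=0$, a contradiction.

Thus $H$ generates $NS(S)$, and we are in the setting of Section \ref{tk}.

{\it The torsor over a big open set.} The discriminant is the dual variety of $S$, and the vanishing cycles are conjugate. By Proposition \ref{general}(c), after scaling, $\Lambda=\ker(H_1(C_b,\Z)\to H_1(S,\Z))$. Each $(\tau-1)\Lambda$ is then saturated. By Theorem \ref{local}(b) and (c), over a big $U$ the smooth loci of $X\to B$ and $K\to B$ are torsors under $P$. Let $\xi\in H^1(U,P)$ be their difference.

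{\it The class $\xi$ extends to $B$.} Let $B'$ be a small ball around any $b\in B$, and put $U'=U\cap B'$. Both fibrations are projective over $B'$ and have multisections there. So $\xi|_{U'}$ is torsion.

The total space $\cC$ is smooth, and the curve $C_b$ is integral. So $H^2(\cC_{U'},R)=H^2(C_b,R)=R$ for $R=\Z$ and $R=\Z/m$. By \eqref{split},
\begin{equation}\label{van}
H^1(U',R^1\pi_*R)=0 .
\end{equation}
For $R=\Z/m$, this shows that $H^1(U',J)$ is torsion-free. A map $U'\to S$ extends to $B'$ and lifts to $\Pic^0(S)$, so $H^1(U',P)$ injects into $H^1(U',J)$. Hence $\xi|_{U'}=0$. For $R=\Z$, \eqref{van} shows that sections of $J$ over $U'$ are exponentials, so they extend to $B'$. Therefore $\xi$ comes from $H^1(B,P)$.

{\it The isomorphism.} We now have an isomorphism over $B$ between $X$ and $K^\xi$ outside subsets of codimension at least two. By \eqref{van} and the irreducibility of the fibers over $U$, the group $H^2(X_{B'},\Q)=H^2(X_{U'},\Q)$ injects into the cohomology of a smooth fiber. The polarizations of $X$ and $K^\xi$ are proportional on that fiber, by Lemma \ref{coh}(c). So, over $B'$, the strict transform of a relatively ample divisor on $X$ is relatively ample on $K^\xi$. The isomorphism therefore extends, and $X\cong K^\xi$.

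Finally, $\alpha(\xi)\ne0$, since otherwise $X$ would deform to $K$ by \eqref{sha}. Proposition \ref{kummer} completes the proof. \qed

\begin{remark}\label{open}
One expects finiteness on a fixed manifold for all fibrations of Definition \ref{def}. Three cases remain unproved here.
\begin{enumerate}
\item The range $n\le64$. The bound comes from Theorem \ref{gs}, applied to elements with $\rk(g-1)=4$.
\item The case $b_2=5$. For $n\ge65$ the proof shows that the general fibers would be isogenous to factors of Prym varieties of curves on an abelian surface with an anti-symplectic involution. We have not excluded this.
\item Moishezon total spaces. We have not shown that these always deform to K\"ahler ones.
\end{enumerate}
\end{remark}

\end{document}
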